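\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\def\G{\mathbb G}
\def\HH{\mathbb H}
\def\RR{\mathbb R}
\def\EE{\mathbb E}
\def\PP{\mathbb P}
\def\LL{\mathcal L}
\def\YY{\mathcal Y}
\def\fa{\mathfrak a}
\def\fg{\mathfrak g}
\def\fh{\mathfrak h}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Symmetry of positive solutions on stratified groups]
{A Gidas--Ni--Nirenberg theorem on Heisenberg and stratified groups and symmetry of Gagliardo--Nirenberg extremals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove symmetry and monotonicity of all positive solutions of semilinear subelliptic equations whose nonlinearity is a power series with nonnegative coefficients. In the Kor\'anyi ball of the Heisenberg group $\HH^n$, for every $n\ge1$, all positive solutions of the Dirichlet problem are cylindrically symmetric. On the whole group the same holds, after a translation, for the extremals of a family of Sobolev and Gagliardo--Nirenberg inequalities with integer exponent. This includes the ground states of the mass-critical nonlinear Schr\"odinger equation on $\HH^1$. No partial symmetry or conformal invariance is assumed, and the equations may be of high order. The results hold on every stratified Lie group, for each isometric involution whose negative eigenspace is abelian. In place of moving planes and rearrangements, we represent a solution by a log-concave Gibbs measure on a random tree and couple this measure optimally with its mirror image.
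\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gidas, Ni and Nirenberg \cite{GNN1,GNN2} proved that positive solutions of $-\Delta u=f(u)$ in a Euclidean ball, with zero boundary values, are radial and decreasing. They proved the same, about some centre, for decaying positive solutions of $-\Delta u+u=u^{q-1}$. Weinstein \cite{W} expressed the best constant in the Gagliardo--Nirenberg inequality through the ground states of this last equation. Symmetry is what makes his formula effective, since it reduces the search for a ground state to an ordinary differential equation.

On the Heisenberg group $\HH^n=\mathbb C^n\times\RR$, with product
$$(z,t)(z',t')=(z+z',\,t+t'+2\,\mathrm{Im}(z\cdot\overline{z'})),$$
the role of $-\Delta$ is played by the positive sub-Laplacian
$$\LL=-\sum_{j=1}^n\big((\partial_{x_j}+2y_j\partial_t)^2+(\partial_{y_j}-2x_j\partial_t)^2\big),\qquad z=x+iy.$$
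Weinstein's formula was extended to $\HH^n$ by Chen and Rocha \cite{CR}, and to graded groups and higher orders by Ruzhansky, Tokmagambetov and Yessirkegenov \cite{RTY}. For $L^2$-norms and powers of $\LL$, the best constant is expressed in \cite{RTY} through the least energy solutions of
\begin{equation}\label{gs}
\LL^{a_1}u+\LL^{a_2}u=|u|^{q-2}u.
\end{equation}
These works give no information on the shape of the solutions. As is stressed in \cite{RTY}, rearrangement inequalities are not available. The method of moving planes is obstructed too, because no nontrivial isometry of $\HH^n$ fixes a hypersurface pointwise. This leaves two basic questions.

\begin{itemize}
\item Is a positive solution of $\LL u=f(u)$ in the Kor\'anyi ball $\{|z|^4+t^2<1\}$, vanishing on the boundary, a function of $|z|$ and $|t|$ only?
\item Do the ground states of \eqref{gs}, and the extremals of the Sobolev and Gagliardo--Nirenberg inequalities, inherit the symmetries of the group?
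\end{itemize}

We work on a non-abelian stratified group $\G$ of homogeneous dimension $Q$, identified with its Lie algebra. By a \emph{reflection} we mean an isometric involutive automorphism $\sigma$ whose $(-1)$-eigenspace is abelian. A function is \emph{$\sigma$-symmetric decreasing} if it is even and nonincreasing along the lines that issue from the fixed set of $\sigma$ in directions of this eigenspace (Definition \ref{refl}). On $\HH^n$ the map $(z,t)\mapsto(-\bar z,-t)$ is a reflection. Its conjugates generate all unitary rotations of $z$.

We prove the following.

\begin{itemize}
\item {\bf (Symmetry in bounded domains)} Let $\Omega\subset\G$ be bounded, convex and invariant under a reflection $\sigma$. Let $f(r)=\sum_{k\ge0}c_kr^k$ with $c_k\ge0$ for $k\ne1$. Then every positive solution of
$$\LL u=f(u)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,$$
is $\sigma$-symmetric decreasing. If also $c_1\ge0$, this remains true for every power $\LL^\ell$ with Navier boundary conditions (Theorem \ref{dom}).

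\item {\bf (Symmetry of ground states and extremals)} Let $q\ge3$ be an integer and $a=Q(\frac12-\frac1q)$. Let $0\le a_2<a<a_1<Q/2$ and $a_1-a_2\le1$. Then, up to a constant factor and a left translation, every least energy solution of \eqref{gs} is $\sigma$-symmetric decreasing for all reflections $\sigma$. So is every extremal of the corresponding Gagliardo--Nirenberg inequality, and of the Sobolev inequality of order $a$ (Theorem \ref{ext}). In fact the conclusion holds for all positive solutions in $L^q$ of the associated integral equations (Theorem \ref{whole}).

\item {\bf (Cylindrical symmetry on the Heisenberg group)} In the Kor\'anyi ball, and on the whole of $\HH^n$, the functions above depend only on $|z|$ and $|t|$. They are nonincreasing in $|t|$ and along dilations (Corollary \ref{heis}).
\end{itemize}

The first result covers the Gelfand nonlinearity $\lambda e^u$ and the nonlinearities $\lambda(1-u)^{-\gamma}$, with $\lambda,\gamma>0$, in all dimensions. It also covers the Brezis--Nirenberg problem on $\HH^1$ and $\HH^2$, where $f(u)=\lambda u+u^3$ and $\lambda u+u^2$ respectively. The solutions need not be stable or minimising. The second result covers
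\begin{equation}\label{mass}
\LL u+u=u^2\quad\text{on }\HH^1.
\end{equation}
Here $q=3=2+4/Q$ is the mass-critical exponent, the case of main interest in \cite{W}.

The proof uses the power series hypothesis in an essential way. It does not reach non-integer powers, and \eqref{mass} is the only subcritical equation $\LL u+u=u^{q-1}$ on a Heisenberg group with integer $q$. We do not prove uniqueness.

Let us describe the earlier work. Birindelli and Prajapat \cite{BP}, and Garofalo and Vassilev \cite{GV}, move planes in the central variables for solutions already assumed to be radial in the horizontal ones. For conformally invariant problems, symmetry follows from an explicit classification. We refer to Jerison and Lee \cite{JL}, to Frank and Lieb \cite{FL}, and to \cite{CLMR,Li} for solutions without energy bounds. Arguments based on the CR inversion and on moving planes in integral form have been put forward in \cite{PV,ZW} for certain scale invariant equations. The isoperimetric problem is treated in the recent preprints \cite{CKL1,CKL2}. To our knowledge, none of these methods applies to the two questions above. In $\RR^n$, Lenzmann and Sok \cite{LS} used an even integer exponent and a Fourier rearrangement to obtain symmetry of higher order minimisers.

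Our proof starts from the following observation. If the Brownian motion on $\G$ is conditioned on the coordinates fixed by $\sigma$, the remaining coordinates have centred Gaussian increments. A positive solution defines a random tree whose edges are Brownian paths. After the same conditioning, the positions of its vertices form a Gibbs measure with an even convex interaction. We show that a stationary measure of this kind differs from its mirror image only by a translation.

Several ingredients are borrowed. Branching representations of semilinear equations go back to McKean \cite{McK}. The correspondence between nonlinear fixed point equations and Gibbs measures on trees is that of Zachary \cite{Z}; see also \cite{EHR,LZ}. Proving uniqueness for convex interactions by coupling two dynamics is an idea of Funaki and Spohn \cite{FuS}. We replace their dynamics by one Metropolis step applied to an optimal coupling, and we use the mass transport principle \cite{AL}.

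Section \ref{s2} fixes the notation. In Section \ref{s3} we decompose the heat semigroup into log-concave kernels. The symmetry theorems are proved in Section \ref{s4} and applied to extremals in Section \ref{s5}. Section \ref{s6} treats the Heisenberg group and other examples.

\section{Preliminaries}\label{s2}

Let $\G$ be a stratified Lie group with Lie algebra $\fg=\fg_1\oplus\dots\oplus\fg_\kappa$, where $\kappa\ge2$; see \cite{FS}. We write $\delta_r$ for the dilations and $|g|$ for a symmetric homogeneous quasi-norm. The homogeneous dimension satisfies
\begin{equation}\label{Qk}
Q=\sum_j j\dim\fg_j\ge1+\tfrac12\kappa(\kappa+1)\ge2\kappa.
\end{equation}
We fix an inner product on $\fg_1$ and put $\LL=-\sum X_j^2$, where $(X_j)$ is an orthonormal basis of left-invariant fields in $\fg_1$. Convexity always refers to exponential coordinates.

Brownian motion on $\G$ is the diffusion $(g_s)$ generated by $-\LL$. For an open set $\Omega$, we denote by $P^\Omega_s$ the semigroup of this diffusion killed on leaving $\Omega$. We use the following known facts.

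\begin{itemize}
\item[(F1)] The heat kernel satisfies $p_s(g)\le Cs^{-Q/2}(1+|g|^2/s)^{-Q}$ \cite{FS}. For connected $\Omega$, the kernel of $P_s^\Omega$ is strictly positive on $\Omega\times\Omega$, by the strong maximum principle \cite{Bony}.
\item[(F2)] For $0<\lambda<Q$, the operator $I_\lambda h(g)=\int|g^{-1}g'|^{-\lambda}h(g')\,dg'$ is bounded from $L^t$ to $L^r$ if $1<t<r<\infty$ and $\frac1t-\frac1r=1-\frac\lambda Q$ \cite{F}.
\item[(F3)] A probability measure $\Lambda$ is called log-concave if
$$\Lambda(\theta A+(1-\theta)B)\ge\Lambda(A)^\theta\Lambda(B)^{1-\theta},\qquad 0<\theta<1.$$
Measures on $\RR^N$ with log-concave densities have this property. So do their marginals and weak limits, and Gaussian measures on separable Banach spaces \cite{P,Bor}.
\item[(F4)] If $W\ne0$ lies in a finite sum of Wiener chaoses, there are $C,\theta>0$ such that $\PP(|W|\le\varepsilon)\le C\varepsilon^\theta$ for all $\varepsilon>0$ \cite{CW}.
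\end{itemize}

\begin{defn}\label{refl}
A \emph{reflection} is an automorphism $\sigma\neq\mathrm{id}$ of $\fg$ with $\sigma^2=\mathrm{id}$, which maps $\fg_1$ isometrically onto itself, and for which $\fa=\ker(\sigma+\mathrm{id})$ is abelian. Put $\fh=\ker(\sigma-\mathrm{id})$. A function $u$ on $\G$ is \emph{$\sigma$-symmetric decreasing} if, for all $Y\in\fh$ and $\xi\in\fa$, the function $r\mapsto u(\exp(Y+r\xi))$ is even on $\RR$ and nonincreasing on $[0,\infty)$.
\end{defn}

Fix a reflection. Both $\fa$ and $\fh$ are graded, $\fh\ne0$ is a subalgebra, and $\fa$ is an ideal. Let $\mathbb Y=\exp\fh$, and let $A_1,\dots,A_k$ be an orthonormal basis of $\fa\cap\fg_1$.

Let $\fh'$ be the subalgebra generated by $\fh\cap\fg_1$, and let $\fa'$ be the span of the vectors $\Ad(y)A_j$, $y\in\mathbb Y$. Then $\fa'\oplus\fh'$ is a subalgebra containing $\fg_1$, so it equals $\fg$. Thus $\mathbb Y$ is stratified and
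\begin{equation}\label{span}
\mathrm{span}\{\Ad(y)A_j:\ y\in\mathbb Y,\ 1\le j\le k\}=\fa.
\end{equation}

All brackets containing two elements of $\fa$ vanish. The Campbell--Hausdorff formula therefore gives $\exp(\xi)\exp(Y)=\exp(Y+T_Y\xi)$, where $T_Y$ is a unipotent linear map of $\fa$. We may thus use the coordinates
$$g=(y,\xi):=\exp(\xi)\,y,\qquad dg=dy\,d\xi.$$
In these coordinates $\sigma(y,\xi)=(y,-\xi)$, and Definition \ref{refl} is a condition on the functions $r\mapsto u(y,r\xi)$. A convex $\sigma$-invariant set $\Omega$ has convex, origin-symmetric sections $\Omega_y=\{\xi:(y,\xi)\in\Omega\}$.

We identify $\fa$ with $\RR^d$ by a basis $e_i\in\fg_{\nu_i}$. Then $|y|\le C|g|$ and $|\xi^i|\le C|g|^{\nu_i}$.

\section{Log-concave decomposition of the heat semigroup}\label{s3}

In this section $\Omega$ is either $\G$ or a bounded convex open set invariant under $\sigma$.

In the coordinates $(y,\xi)$ we have
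$$\LL=\LL_{\mathbb Y}-\sum_j(\Ad(y)A_j\cdot\nabla_\xi)^2,$$
where $\LL_{\mathbb Y}$ is the sub-Laplacian of $\mathbb Y$. So Brownian motion started at $(y,\xi)$ has the form $(\eta_r,\xi_r)$, where $\eta$ is Brownian motion on $\mathbb Y$ and
$$\xi_r=\xi+\sqrt2\sum_j\int_0^r\Ad(\eta_{r'})A_j\,dB^j_{r'},$$
with standard Brownian motions $B^j$ independent of $\eta$. Given $\eta$, the process $\xi_r$ has independent centred Gaussian increments. The covariance of the increment over an interval $I$ is
$$\Sigma_I=2\sum_j\int_I(\Ad(\eta_r)A_j)^{\otimes2}\,dr.$$

Write $\omega=(s,\eta)$ for a path $\eta:[0,s]\to\mathbb Y$, write $\bar\omega$ for the reversed path, and put $\Sigma_\omega=\Sigma_{[0,s]}$. Let $\mathbb W_y^s$ be the law of Brownian motion on $\mathbb Y$ started at $y$ and run for time $s$. The measure $dy\,\mathbb W^s_y$ is invariant under reversal, since $\LL_{\mathbb Y}$ is symmetric.

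\begin{thm}\label{dec}
There are measurable kernels $k_\omega=e^{-V_\omega}$ on $\RR^d\times\RR^d$, with $0\le k_\omega\le(\det\Sigma_\omega)^{-1/2}$, such that
\begin{equation}\label{Ps}
P_s^\Omega h(y,\xi)=\int\mathbb W^s_y(d\eta)\int k_\omega(\xi,\xi')\,h(\eta_s,\xi')\,d\xi'.
\end{equation}
For every $s$ and $dy\,\mathbb W_y^s$-almost every path, they have the following properties.
\begin{itemize}
\item[(a)] $k_\omega(\xi,\xi')=k_{\bar\omega}(\xi',\xi)=k_\omega(-\xi,-\xi')$.
\item[(b)] The function $V_\omega(\xi,\xi')-\frac12\langle\Sigma_\omega^{-1}(\xi'-\xi),\xi'-\xi\rangle$ is convex, with values in $(-\infty,\infty]$. It is constant if $\Omega=\G$.
\item[(c)] On almost every line parallel to a coordinate axis, $k_\omega(\cdot,\xi')$ is continuous for every $\xi'$.
\end{itemize}
\end{thm}

We need two lemmas.

\begin{lem}\label{cov}
Let $\Sigma$ denote $\Sigma_{[0,1]}$ for a path started at the identity. Then $\|\Sigma\|$ and $\|\Sigma^{-1}\|$ have finite moments of all orders. Under $\mathbb W^s_y$, the matrix $\Sigma_\omega$ has the law of $\Ad(y)\delta_{\sqrt s}\Sigma\delta_{\sqrt s}\Ad(y)^T$.
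\end{lem}

\begin{proof}
The last statement follows from left invariance and scaling. The coordinates of $\eta_r$ are iterated stochastic integrals. Hence the entries of $\Sigma$ and its determinant lie in a finite sum of Wiener chaoses, and have all moments.

By the Cauchy--Binet formula,
$$\det\Sigma=\frac{2^d}{d!}\int_{[0,1]^d}\sum_{j_1,\dots,j_d}\det\big(\Ad(\eta_{r_1})A_{j_1},\dots,\Ad(\eta_{r_d})A_{j_d}\big)^2\,dr.$$
By \eqref{span}, the integrand is a nonzero polynomial in $(\eta_{r_1},\dots,\eta_{r_d})$. This vector has a density for distinct positive times, so $\det\Sigma>0$ almost surely.

Now split $[0,1]$ into $N$ equal intervals $I$. We have $\det\Sigma\ge\det\Sigma_I$ for each of them. These $N$ determinants are independent and identically distributed, because $\det\Ad(y)|_{\fa}=1$. By (F4) and scaling, $\PP(\det\Sigma\le\varepsilon)\le C_N\varepsilon^{N\theta}$, with $\theta$ independent of $N$. It remains to use $\|\Sigma^{-1}\|\le\|\Sigma\|^{d-1}/\det\Sigma$.
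\end{proof}

\begin{lem}\label{exit}
Let $\Omega$ be bounded and convex. For almost every point of $\partial\Omega$ with respect to surface measure, Brownian motion started there almost surely leaves $\overline\Omega$ at arbitrarily small times.
\end{lem}

\begin{proof}
We use the bracket argument of Derridj \cite{D}. Locally, in linear coordinates $(x',x_N)$, the boundary is the graph of a convex function $\varphi$. For a smooth vector field $U=(U',U_N)$, put $\tau_U=U_N-U'\cdot\nabla\varphi$, evaluated on the graph.

By Alexandrov's theorem, $\nabla\varphi$ has a symmetric derivative almost everywhere. So at almost every point of $\{\tau_U=\tau_W=0\}$ we have $\nabla\tau_U=\nabla\tau_W=0$, and hence
$$\tau_{[U,W]}=U'\cdot\nabla\tau_W-W'\cdot\nabla\tau_U=0.$$
The iterated brackets of the $X_j$ span the tangent space of $\G$. The set where all $\tau_{X_j}$ vanish is therefore null.

At almost every boundary point there is thus a supporting affine function $L$, vanishing at that point, with some $X_jL\ne0$ there. The It\^o process $L(g_r)$ starts at zero with nonzero diffusion coefficient and continuous drift. So it takes both signs at arbitrarily small times.
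\end{proof}

\begin{proof}[Proof of Theorem \ref{dec}]
Almost surely $\Sigma_I$ is invertible for all nontrivial intervals $I$. Let $\gamma_I$ be the centred Gaussian density with covariance $\Sigma_I$. Given $\eta$, the bridge from $\xi$ to $\xi'$ is
$$\xi_r=\xi+\Sigma_{[0,r]}\Sigma_\omega^{-1}(\xi'-\xi)+b_r,$$
where $b$ is a continuous centred Gaussian process whose law does not depend on $\xi,\xi'$. Define
$$k_\omega(\xi,\xi')=\gamma_{[0,s]}(\xi'-\xi)\,\PP\big(\xi_r\in\Omega_{\eta_r}\text{ for all }r\in[0,s]\big).$$
Then \eqref{Ps} holds. The condition in parentheses defines an open, convex, origin-symmetric set of triples $(\xi,\xi',b)$. This gives the evenness in (a) and, by (F3), property (b). The first identity in (a) holds because products of the even densities $\gamma_I$ are unchanged by time reversal.

It remains to prove (c) for bounded $\Omega$. Let $T$ be the exit time from $\Omega$, and put $M=\sup\gamma_{[s/2,s]}$. For $0<\varepsilon\le s/2$, let $k_{[\varepsilon,s]}\le M$ be the kernel of the restricted path. The Markov property gives
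$$0\le\int\gamma_{[0,\varepsilon]}(\zeta-\xi)k_{[\varepsilon,s]}(\zeta,\xi')\,d\zeta-k_\omega(\xi,\xi')\le M\,\PP_\xi(T\le\varepsilon\mid\eta).$$
The integral is continuous in $\xi$. As $\varepsilon\to0$, the right side tends to zero locally uniformly in $\Omega_y$. So $k_\omega(\cdot,\xi')$ is continuous in $\Omega_y$, and it vanishes outside $\Omega_y$.

Next,
$$k_\omega(\xi,\xi')\le M\,\PP_\xi\big(g_r\in\overline\Omega\text{ for all }r\le s/2\mid\eta\big),$$
and the right side is upper semicontinuous in $\xi$. Projection along $e_i$ is Lipschitz on $\partial\Omega$, so it maps the exceptional set of Lemma \ref{exit} to a null set. By Fubini's theorem, for almost every path and almost every line parallel to $e_i$, the right side vanishes at both endpoints of the intersection of the line with $\Omega_y$. This proves (c).
\end{proof}

\section{Symmetry of positive solutions of nonlinear subelliptic equations}\label{s4}

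Throughout this section $f(r)=\sum_{k\ge0}c_kr^k$. When we write $f(u)$, it is understood that $f$ is a monomial, or that $u$ is bounded and $\sup u$ is smaller than the radius of convergence.

\begin{thm}\label{dom}
Let $\sigma$ be a reflection and let $\Omega\subset\G$ be a bounded convex open set invariant under $\sigma$. Let $\ell\ge1$ be an integer. Assume that $c_k\ge0$ for all $k$, except that $c_1$ may be any real number if $\ell=1$. Let $u>0$ satisfy
$$\LL^\ell u=f(u)\quad\text{in }\Omega,$$
where $u,\LL u,\dots,\LL^{\ell-1}u$ belong to $C^2(\Omega)\cap C(\overline\Omega)$ and vanish on $\partial\Omega$. Then $u$, extended by zero, is $\sigma$-symmetric decreasing.
\end{thm}

\begin{thm}\label{whole}
Let $q\ge3$ be an integer and $a=Q(\frac12-\frac1q)$. Let $m$ be a positive measure on $(0,\infty)$ with $m((0,s])\le Cs^a$ for all $s>0$. Assume that $c_k\ge0$ for all $k$, and that $c_k=0$ for $k<q-1$. Let $u\in L^q(\G)$ be a positive solution of
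$$u=\int_0^\infty e^{-s\LL}f(u)\,m(ds).$$
Then there is $g_0\in\G$ such that $u(g_0\,\cdot)$ is $\sigma$-symmetric decreasing for every reflection $\sigma$.
\end{thm}

We prove the two theorems together. First we need a decay estimate.

\begin{lem}\label{decay}
In Theorem \ref{whole}, the function $u$ is continuous and $u(g)\le C(1+|g|)^{-\lambda}$, where $\lambda=2Q/q=Q-2a$.
\end{lem}

\begin{proof}
Summing (F1) over dyadic intervals of $s$ gives $\int p_s(g)\,m(ds)\le C|g|^{-\lambda}$. Hence $u\le I_\lambda(Wu)$, where $W=Cu^{q-2}\in L^{Q/(Q-\lambda)}$.

Let $W_M$ be the restriction of $W$ to $\{u>M\}\cup\{|g|>M\}$. Put $T_Mh=I_\lambda(W_Mh)$ and $\chi=(1+|g|)^{-\lambda}$. Then $u\le T_Mu+C_M\chi$. By (F2) and H\"older's inequality, the norm of $T_M$ on $L^r$ tends to zero as $M\to\infty$, for each $r\in(q/2,\infty)$. Iterating in $L^q$, we obtain for all large $M$
\begin{equation}\label{neu}
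u\le C_M\sum_{j\ge0}T_M^j\chi.
\end{equation}
Therefore $u\in L^r$ for all $r\in(q/2,\infty)$. So $W\in L^r$ for all $r$ near $Q/(Q-\lambda)$, and H\"older's inequality gives $\sup I_\lambda W_M\to0$.

Since $1+|g|\le C(1+|g'|+|g^{-1}g'|)$, we have
$$|g^{-1}g'|^{-\lambda}\chi(g')\le C\chi(g)\big(|g^{-1}g'|^{-\lambda}+|g'|^{-\lambda}\big).$$
Thus $T_M\chi\le\chi/2$ for large $M$, and \eqref{neu} gives the bound. Finally, $u$ is the convolution of $f(u)\in L^1\cap L^\infty$ with a kernel in $L^1+L^\infty$, so it is continuous.
\end{proof}

We now put both problems in one form. In Theorem \ref{whole} take $\Omega=\G$. In Theorem \ref{dom} with $\ell=1$, choose $c>|c_1|$, replace $f(r)$ by $f(r)+cr$, and put $m(ds)=e^{-cs}ds$. For $\ell\ge2$ put $m(ds)=s^{\ell-1}ds/(\ell-1)!$. By hypothesis or by It\^o's formula, we have in all cases
\begin{equation}\label{int}
u=Kv,\qquad v=f(u)1_\Omega,\qquad K=\int_0^\infty P_s^\Omega\,m(ds).
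\end{equation}
All $c_k$ are now nonnegative, and $v\in L^1\cap L^\infty$ is positive on $\Omega$. Fix a reflection $\sigma$ preserving $\Omega$, and set
$$Z=\int uv\,dg,\qquad \mu=Z^{-1}uv\,dg,\qquad \nu_y(d\omega)=m(ds)\,\mathbb W_y^s(d\eta).$$

\subsection*{The random tree of a solution}
We consider locally finite trees with a cyclic order of the edges at each vertex, and with a directed root edge $(o,o')$. Each vertex $x$ has a position $g_x=(y_x,\phi_x)\in\Omega$. Each directed edge $(x,x')$ carries a path $\omega_{xx'}$ from $y_x$ to $y_{x'}$, and $\omega_{x'x}$ is its reverse. The duration of the path is called the \emph{length} of the edge. With local convergence, these marked trees form a Polish space.

Let $\alpha$ be the map that reverses the root edge. Let $\beta$ replace the root edge by the next edge leaving $o$. A law on marked trees is \emph{stationary} if it is invariant under $\alpha$ and $\beta$. The root can be moved to any directed edge by these maps. So an almost sure property of the root of a stationary tree holds almost surely at all edges.

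Define a law $\PP$ as follows. The root edge and its endpoints $g=(y,\xi)$ and $g'=(\eta_s,\xi')$ have law
\begin{equation}\label{root}
Z^{-1}v(g)\,k_\omega(\xi,\xi')\,v(g')\,dy\,\nu_y(d\omega)\,d\xi\,d\xi'.
\end{equation}
From both endpoints we grow independent branching processes. A vertex at $g=(y,\xi)$ has $j$ ordered children with probability $c_ju(g)^j/v(g)$. The edges to the children and their endpoints $g'=(\eta_s,\xi')$ are independent, with law
$$u(g)^{-1}k_\omega(\xi,\xi')\,v(g')\,\nu_y(d\omega)\,d\xi'.$$
These are probability laws by \eqref{int}, and $g_o$ has law $\mu$. In the cyclic order, the edge to the parent precedes the edges to the children; $o$ and $o'$ count as each other's parent.

Let $\YY_0$ denote the tree with its paths, without the field $\phi$.

\begin{lem}\label{tree}
The law $\PP$ is stationary and has the following properties.
\begin{itemize}
\item[(i)] Let $B$ be a ball about $o$ for the graph distance. Given $\YY_0$ and the values of $\phi$ outside $B$, the field $\phi|_B$ has density proportional to $\prod k_{\omega_{xx'}}(\phi_x,\phi_{x'})$. The product is over the undirected edges meeting $B$.
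\item[(ii)] For all small $\varepsilon>0$, the connected components formed by the edges of length at most $\varepsilon$ are almost surely finite.
\end{itemize}
\end{lem}

\begin{proof}
Invariance under $\alpha$ follows from \eqref{root} and Theorem \ref{dec}(a).

Generating the $j$ children of a vertex at $g$ replaces the factor $v(g)$ in the density by $c_j$ times a product of $j$ factors $k_\omega(\xi,\xi')v(g')$. So the part of the tree within distance $N+1$ of $o$ has density
$$Z^{-1}\prod_{\mathrm{dist}(x,o)\le N}c_{\deg x-1}\prod_{\text{edges}}k_{\omega_{xx'}}(\phi_x,\phi_{x'})\prod_{\mathrm{dist}(x,o)=N+1}v(g_x).$$
The reference measure consists of $dy_o$, of $\nu_{y_x}(d\omega_{xx'})$ for the edges directed away from $o$, and of $d\phi_x$ for all vertices. This expression is invariant under cyclic permutations of the branches at $o$, which gives invariance under $\beta$. It also gives (i), by martingale convergence as $N\to\infty$.

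Let $K_\varepsilon$ be the part of $K$ with $s\le\varepsilon$. Consider the non-backtracking paths that start with the root edge and consist of $N$ edges of length at most $\varepsilon$. Their expected number is
$$Z^{-1}\int v\,K_\varepsilon\big(f'(u)K_\varepsilon\big)^{N-1}v\,dg\le C\|f'(u)\|_\infty^{N-1}\,m((0,\varepsilon])^N.$$
For small $\varepsilon$ this tends to zero as $N\to\infty$. Stationarity and local finiteness give (ii).
\end{proof}

We enlarge $\YY_0$ slightly; this is needed only for the monotonicity. Let $\mathcal F_N$ be generated by $\YY_0$ and the $\phi_x$ with $\mathrm{dist}(x,o)>N$. The $\sigma$-field $\mathcal F_\infty=\bigcap_N\mathcal F_N$ does not depend on the choice of root. Mark each vertex $x$ with the conditional law $\Lambda_x$ of $\phi_x$ given $\mathcal F_\infty$. Let $\YY$ be $\YY_0$ together with these marks.

We still write $\PP$ for the law of $(\YY,\phi)$, which is stationary. Since $\YY$ is $\mathcal F_\infty$-measurable, Lemma \ref{tree}(i) holds with $\YY$ in place of $\YY_0$, and $\Lambda_o$ is the conditional law of $\phi_o$ given $\YY$. By reverse martingale convergence, $\Lambda_o$ is the weak limit of the conditional laws of $\phi_o$ given $\mathcal F_N$. Hence, by Lemma \ref{tree}(i) and (F3),
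\begin{equation}\label{lc}
\Lambda_o\text{ is almost surely log-concave.}
\end{equation}

A convex function is differentiable almost everywhere in its domain. So the gradient in the first variable,
$$J=\nabla_1V_{\omega_{oo'}}(\phi_o,\phi_{o'}),$$
is defined almost surely. Let $s$ be the length of the root edge, and put $w(y)=e^{-|y|}$.

\begin{lem}\label{mom}
We have $\EE[w(y_o)|\phi_o|^2]<\infty$. For each $i$ there is $p_i\in[1,\infty)$, with conjugate exponent $p_i'$, such that
$$\phi_o^i\in L^{p_i'}(\PP)\quad\text{and}\quad J^i1_{\{s>\varepsilon\}}\in L^{p_i}(\PP)\ \text{ for all }\varepsilon>0.$$
\end{lem}

\begin{proof}
Suppose first that $\Omega$ is bounded, and take $p_i=1$. Only the statement on $J^i$ needs proof. On a line, the total variation of a log-concave function is at most twice its supremum. Hence
$$\iint|\partial_{\xi^i}k_\omega|\,d\xi\,d\xi'\le C(\det\Sigma_\omega)^{-1/2}.$$
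Moreover $k_\omega=0$ unless the path stays in a fixed bounded subset of $\mathbb Y$, which has probability at most $Ce^{-cs}$. By \eqref{root}, Lemma \ref{cov} and the Cauchy--Schwarz inequality,
$$\EE[|J^i|;\,s>\varepsilon]\le C_\varepsilon\int_\varepsilon^\infty e^{-cs/2}\,m(ds)<\infty.$$

Now let $\Omega=\G$. By Lemma \ref{decay}, $uv\le C(1+|g|)^{-2Q}$. Thus $|g_o|\in L^\rho(\PP)$ for every $\rho<Q$. By \eqref{Qk} we also have $|\xi|^2uv\le C(1+|\exp\xi|)^{-Q}$. This is integrable over $\fa$, whose homogeneous dimension is less than $Q$. The first assertion follows.

Here $J=\Sigma_\omega^{-1}(\phi_o-\phi_{o'})$. Put $J_0=\Ad(y_o)^TJ$. By homogeneity of the entries of $\Ad(y^{-1})$,
\begin{equation}\label{J0}
|J^i|\le C(1+|g_o|)^{\kappa-\nu_i}|J_0|.
\end{equation}
Let $\mathbf E_g$ denote expectation for Brownian motion started at $g$ and run for time $s$. Under this law $J_0$ is, given the path $\eta$, a centred Gaussian vector. Its covariance is distributed as $\delta_{\sqrt s}^{-1}\Sigma^{-1}\delta_{\sqrt s}^{-1}$. So, for $s>\varepsilon$, each of its $L^r$ norms is at most $C_{r,\varepsilon}s^{-1/2}$. With $\theta=Q/(2a)>1$, H\"older's inequality and (F1) give
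$$\mathbf E_g[|J_0|^rv(g_s)]\le Cs^{-r/2}\big(e^{-s\LL}v^\theta(g)\big)^{1/\theta}\le Cs^{-r/2-a}.$$
Therefore, for every $r\ge1$,
$$\EE[|J_0|^r;\,s>\varepsilon]\le C\|v\|_1\int_\varepsilon^\infty s^{-r/2-a}\,m(ds)<\infty.$$
Choose $\rho\in(\kappa,Q)$ and $p_i'=\rho/\nu_i$. Then $1/p_i>(\kappa-\nu_i)/\rho$, and the lemma follows from \eqref{J0} and H\"older's inequality.
\end{proof}

\subsection*{Coupling with the mirror image}
A \emph{coupling} is a stationary law of a triple $(\YY,\phi,\psi)$ such that both $(\YY,\phi)$ and $(\YY,-\psi)$ have law $\PP$. Taking $\psi=-\phi$ shows that couplings exist. They form a weakly closed set, which is tight because the marginals are fixed. The cost
$$\EE[w(y_o)|D_o|^2],\qquad D_x=\phi_x-\psi_x,$$
is lower semicontinuous, and it is finite by Lemma \ref{mom}. From now on we fix a coupling of minimal cost.

The kernels $k_\omega$ are even, so $\psi$ also has the property in Lemma \ref{tree}(i). A star will denote a quantity computed from $\psi$ instead of $\phi$. Define
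$$A=\EE[D_o\cdot(J-J^*)\mid\YY].$$
By Lemma \ref{mom}, $A$ is well defined and is integrable on $\{s>\varepsilon\}$ for each $\varepsilon>0$. We write $A_{xx'}$ for its value when the root is moved to $(x,x')$.

\begin{lem}\label{loc}
Almost surely $\sum_{x\sim o}A_{ox}\le0$.
\end{lem}

\begin{proof}
Given $\YY$ and the other values of $\phi$, the vector $\phi_o$ has density proportional to
$$\varrho(\xi)=e^{-H(\xi)}=\prod_{x\sim o}k_{\omega_{ox}}(\xi,\phi_x).$$
Put $F=\nabla H(\phi_o)=\sum_{x\sim o}J_{ox}$. It suffices to prove, for each $i$, that
\begin{equation}\label{goal}
\EE[D_o^i(F^i-F^{*i})\mid\YY]\le0.
\end{equation}
Fix $i$ and put $p=p_i$. Let $E$ be a $\beta$-invariant, $\YY$-measurable event on which $\deg o$ is bounded and the lengths of the edges at $o$ are bounded away from zero. Then $F^i1_E$ and $F^{*i}1_E$ lie in $L^p$. By moving the root, we regard $E$ as a property of vertices.

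\emph{Step 1: a competing coupling.} Give each vertex a fair coin, a fair sign $\tau\in\{\pm1\}$ and a uniform variable $U\in[0,1]$, all independent. Call a vertex \emph{active} if it has property $E$, its coin shows heads, and the coins of all its neighbours show tails.

Let $h>0$. If $o$ is active, replace $\phi_o$ by $\phi_o+\tau he_i$ unless $U<r_h^\tau$, where
$$r_h^\pm=\Big(1-\frac{\varrho(\phi_o\pm he_i)}{\varrho(\phi_o)}\Big)_+.$$
Apply the same rule at every active vertex. Update $\psi$ by the corresponding starred rule, using the same coins, signs and uniform variables.

Each single update is a Metropolis step, so it preserves the law of the field given $\YY$ and the coins. Active vertices are never adjacent. Hence the updates do not interfere, and any finite set of coordinates is affected by finitely many of them. Both marginals are therefore preserved. The rule does not refer to the root, so the result is again a coupling.

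\emph{Step 2: the rejection probabilities.} We claim that
\begin{equation}\label{rej}
h^{-1}r_h^\pm1_E\longrightarrow(\pm F^i)_+1_E\quad\text{in }L^p\text{ as }h\to0.
\end{equation}
Almost sure convergence is clear. Condition on everything except $\phi_o^i$, and regard $\varrho$ as a function of this one variable. It is log-concave, and continuous by Theorem \ref{dec}(c). Hence $\varrho^{1/p}$ is absolutely continuous. Since $1-z^p\le p(1-z)$ for $0\le z\le1$,
$$r_h^+(t)\varrho(t)^{1/p}\le p\big(\varrho(t)^{1/p}-\varrho(t+h)^{1/p}\big)_+\le\int_t^{t+h}(H')_+\varrho^{1/p}.$$
Minkowski's inequality gives $\|h^{-1}r_h^+1_E\|_p\le\|(F^i)_+1_E\|_p$. Together with almost sure convergence and Fatou's lemma, this gives convergence of the norms, and hence convergence in $L^p$. The same argument applies to $r_h^-$ and to the starred quantities.

\emph{Step 3: the change of cost.} Let $R$ and $R^*$ be the indicators of rejection at $o$. If $o$ is active, $D_o$ becomes $D_o-\tau h(R-R^*)e_i$. By minimality,
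$$0\le\EE\Big[w(y_o)1_E\,2^{-1-\deg o}\big(-2h\tau D_o^i(R-R^*)+h^2(R-R^*)^2\big)\Big].$$
By \eqref{rej}, the last term contributes $O(h^3)$. Divide by $h^2$, average over $U$ and $\tau$, and let $h\to0$. Since $D_o^i\in L^{p'}$, we obtain
$$\EE\big[w(y_o)1_E\,2^{-1-\deg o}D_o^i(F^i-F^{*i})\big]\le0.$$
The left side of \eqref{goal} is $\beta$-invariant. So the set where it is positive is a countable union of admissible events $E$, and \eqref{goal} follows.
\end{proof}

\begin{lem}\label{const}
Almost surely $D_x$ does not depend on the vertex $x$.
\end{lem}

\begin{proof}
By Theorem \ref{dec}(a), the pair $(J_{oo'},J_{o'o})$ is the full gradient of $V_\omega$ at $(\phi_o,\phi_{o'})$, where $\omega=\omega_{oo'}$. Gradients of convex functions are monotone, so Theorem \ref{dec}(b) gives
\begin{equation}\label{mono}
A_{oo'}+A_{o'o}\ge\EE\big[\langle\Sigma_\omega^{-1}(D_o-D_{o'}),D_o-D_{o'}\rangle\mid\YY\big]\ge0.
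\end{equation}

The variable $A$ need not be integrable, so we treat the short edges separately. Take $\varepsilon$ as in Lemma \ref{tree}(ii). Call an edge \emph{short} if its length is at most $\varepsilon$, and \emph{long} otherwise. Let $\mathcal C$ be the finite set of directed edges whose initial vertex is $o$ or is joined to $o$ by short edges.

By Lemma \ref{loc}, the sum of $A$ over $\mathcal C$ is nonpositive. Each short edge of $\mathcal C$ occurs with both orientations. By \eqref{mono}, the sum $S$ of $A$ over the long edges of $\mathcal C$ is therefore nonpositive.

The set $\mathcal C$ is the orbit of the root under two measure preserving maps: $\beta$, and the map that reverses the root edge when it is short. Averaging an integrable function over finite orbits preserves its expectation. Hence
$$\tfrac12\EE[A_{oo'}+A_{o'o};\,s>\varepsilon]=\EE[A;\,s>\varepsilon]=\EE\big[S/|\mathcal C|\big]\le0.$$
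By \eqref{mono}, $D_o=D_{o'}$ almost surely on $\{s>\varepsilon\}$. Let $\varepsilon\to0$ and use stationarity.
\end{proof}

\begin{proof}[Proof of Theorems \ref{dom} and \ref{whole}]
We first show that there is a deterministic $b\in\RR^d$, equal to zero if $\Omega$ is bounded, such that
\begin{equation}\label{even}
\Lambda_o\text{ is almost surely symmetric about }b.
\end{equation}

On the event that the tree is finite, $\Lambda_o$ is a marginal of the even density in Lemma \ref{tree}(i), so it is symmetric about $0$. If $\Omega=\G$, then $c_0=0$ and this event is null.

Suppose that the tree is infinite with positive probability. Let $\pi(g)$ be the probability that a vertex at $g$ has infinitely many descendants, and put $v_\infty=\pi v$. Then $f$ is not constant, and $Kv_\infty>0$ on $\Omega$ by (F1). So $\pi>0$ on $\Omega$.

Start from an endpoint of the root edge that has infinitely many descendants, and repeatedly pass to the first child with the same property. This ray is determined by $\YY$. The positions along it form a Markov chain with transition operator
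$$\chi\longmapsto K(v_\infty\chi)/Kv_\infty.$$
The chain is reversible for the probability measure $\mu_\infty$ proportional to $v_\infty Kv_\infty\,dg$; note that $v_\infty Kv_\infty\le uv$. Its transition density is positive, so it is ergodic. Its initial law is absolutely continuous. Hence the empirical measures of the positions along the ray converge weakly to $\mu_\infty$, almost surely.

Let $D$ be the common value in Lemma \ref{const}. We apply the last statement to both $\phi$ and $-\psi=D-\phi$. It shows that, almost surely on infinite trees, $\mu_\infty$ is invariant under $(y,\xi)\mapsto(y,D-\xi)$. At most one vector $D$ has this property, because a probability measure is not invariant under a nonzero translation. Call this vector $2b$. If $\Omega$ is bounded, the support $\overline\Omega$ of $\mu_\infty$ is also invariant under $(y,\xi)\mapsto(y,-\xi)$, which forces $b=0$.

Given $\YY$, both $\phi_o$ and $-\psi_o$ have law $\Lambda_o$. On infinite trees $-\psi_o=2b-\phi_o$. This proves \eqref{even}.

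Let $B\subset\RR^d$ be a ball centred at $0$, and let $\xi\in\RR^d$. By \eqref{lc} and \eqref{even}, the function $r\mapsto\Lambda_o(b+r\xi+B)$ is even and log-concave. So it is nonincreasing for $r\ge0$. Multiply it by the indicator of $\{y_o\in B'\}$, where $B'$ is a ball about $y\in\mathbb Y$, and take expectations. Thus $r\mapsto\mu(B'\times(b+r\xi+B))$ is even and nonincreasing for $r\ge0$.

The density $Z^{-1}uf(u)$ of $\mu$ is continuous, and $t\mapsto tf(t)$ is strictly increasing. Shrinking both balls, we find that
\begin{equation}\label{fin}
r\mapsto u(y,b+r\xi)\ \text{ is even, and nonincreasing for }r\ge0.
\end{equation}
For bounded $\Omega$ we have $b=0$, and Theorem \ref{dom} is proved.

For Theorem \ref{whole}, it remains to find a centre common to all reflections. Since $\int|g|^\kappa d\mu<\infty$, we may consider the equation
$$\int\log(g_0^{-1}g)\,d\mu(g)=0.$$
Its component in $\fg_j$ expresses the $j$-th component of $\log g_0$ through the preceding ones. So it has exactly one solution $g_0$. After a left translation of $u$, we may assume that $g_0$ is the identity.

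Let $\sigma$ be any reflection, and take $b$ as in \eqref{fin}. The measure $\mu$ is invariant under $g\mapsto\exp(2b)\sigma(g)$. Hence $\exp(2b)$ also solves the equation, and $b=0$.
\end{proof}

\section{Extremals in the Gagliardo--Nirenberg and Sobolev inequalities}\label{s5}

Let $q>2$ and $a=Q(\frac12-\frac1q)$. We consider the Sobolev inequality
\begin{equation}\label{sob}
\|u\|_q\le C\|\LL^{a/2}u\|_2.
\end{equation}
For $0\le a_2<a<a_1<Q/2$, we also consider the Gagliardo--Nirenberg inequality of \cite{RTY},
\begin{equation}\label{gn}
\|u\|_q\le C\|\LL^{a_1/2}u\|_2^\theta\,\|\LL^{a_2/2}u\|_2^{1-\theta},\qquad a=\theta a_1+(1-\theta)a_2.
\end{equation}
An \emph{extremal} is a nonzero function, possibly complex valued, that gives equality with the best constant. By \cite{RTY}, the least energy solutions of \eqref{gs} are extremals of \eqref{gn}.

\begin{thm}\label{ext}
Let $q\ge3$ be an integer. Let $u$ be an extremal of \eqref{sob}, or of \eqref{gn} with $a_1-a_2\le1$. Then there are $c\in\mathbb C\setminus\{0\}$ and $g_0\in\G$ such that $cu(g_0\,\cdot)$ is positive and $\sigma$-symmetric decreasing for every reflection $\sigma$.
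\end{thm}

\begin{proof}
Put $\Phi(\lambda)=\lambda^a$ in the case of \eqref{sob}, and $\Phi(\lambda)=\lambda^{a_1}+\lambda^{a_2}$ in the case of \eqref{gn}. The function $1/\Phi$ is completely monotone. In the second case this holds because it is the product of $\lambda^{-a_2}$ and $(1+\lambda^{a_1-a_2})^{-1}$. By Bernstein's theorem, $1/\Phi(\lambda)=\int e^{-s\lambda}m(ds)$ for a positive measure $m$ on $(0,\infty)$. Moreover
$$m((0,s])\le e/\Phi(1/s)\le es^a.$$
So $K=\Phi(\LL)^{-1}$ is an operator of the type in Theorem \ref{whole}, with a strictly positive kernel.

Let $S$ be the best constant in
\begin{equation}\label{add}
\|u\|_q^2\le S\|\Phi(\LL)^{1/2}u\|_2^2.
\end{equation}
In the case of \eqref{gn}, replace $u$ by $r^{Q/q}u\circ\delta_r$. This preserves $\|u\|_q$ and multiplies $\|\LL^{a_j/2}u\|_2$ by $r^{a_j-a}$. Minimising over $r$ shows that \eqref{add} is equivalent to \eqref{gn}, and that a dilate of our extremal gives equality in \eqref{add}. The conclusion of the theorem is invariant under dilations, so we may assume that $u$ itself gives equality.

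After multiplying $u$ by a constant, the Euler--Lagrange equation reads $u=Kv$, with $v=|u|^{q-2}u$. Then $S=\|u\|_q^{2-q}$. The dual form of \eqref{add} gives
$$S\|v\|_{q'}^2=\|u\|_q^q=\langle Kv,v\rangle\le\langle K|v|,|v|\rangle\le S\|v\|_{q'}^2.$$
Since the kernel is strictly positive, $v$ has constant phase. We may thus assume that $u=Ku^{q-1}>0$, and Theorem \ref{whole} applies.
\end{proof}

\section{The Heisenberg group and further examples}\label{s6}

Call a function $u$ on $\HH^n$ \emph{cylindrically decreasing} if it has the following properties: it depends only on $|z|$ and $|t|$, it is nonincreasing in $|t|$, and both $u(rz,rt)$ and $u(rz,r^2t)$ are nonincreasing in $r\ge0$.

\begin{cor}\label{heis}
Let $n\ge1$.
\begin{itemize}
\item[(i)] Let $\Omega\subset\HH^n$ be a bounded convex open set invariant under rotations of $z$ and under $t\mapsto-t$, for example a Kor\'anyi ball. Every solution as in Theorem \ref{dom} is cylindrically decreasing.
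\item[(ii)] Every solution as in Theorem \ref{whole}, and every extremal as in Theorem \ref{ext}, is cylindrically decreasing up to a left translation and a constant factor.
\item[(iii)] Every positive solution $u\in C^2(\HH^1)$ of \eqref{mass} that tends to zero at infinity is cylindrically decreasing up to a left translation.
\end{itemize}
\end{cor}

\begin{proof}
The map $\sigma(z,t)=(-\bar z,-t)$ is a reflection, with $\fa=\RR^n\times\RR$ and $\fh=i\RR^n$. So is $U\sigma U^{-1}$ for every $U\in U(n)$. The group generated by these reflections is normalised by $U(n)$. For diagonal $U$ it contains $U\sigma U^{-1}\sigma=U^2$. Hence it contains all diagonal unitary matrices, and so all of $U(n)$.

Let $u$ be symmetric decreasing for all these reflections. Then it depends only on $|z|$ and $|t|$. Moreover $u(rx+iy,rt)$ is nonincreasing in $r\ge0$. Taking $x=0$ gives monotonicity in $|t|$, and taking $y=0$ gives monotonicity of $u(rz,rt)$. Together these give monotonicity of $u(rz,r^2t)$. This proves (i) and (ii).

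In (iii), we have $\LL u+\frac12u\le0$ outside a compact set. For small $\gamma>0$, the function $\chi=\exp(-\gamma(1+|z|^4+t^2)^{1/4})$ satisfies $\LL\chi+\frac12\chi\ge0$. The maximum principle gives $u\le C\chi$. Hence $u\in L^3$ and $u=(1+\LL)^{-1}u^2$. Theorem \ref{whole} applies with $q=3$, $a=2/3$ and $m(ds)=e^{-s}ds$.
\end{proof}

\begin{rem}
The mass-critical inequality on $\HH^1$,
$$\int|u|^3\le C\,\|\LL^{1/2}u\|_2^2\,\|u\|_2,$$
has extremals \cite{CR}. By Corollary \ref{heis}, they are left translates of functions $U(|z|^2,t)$. The best constant is therefore given by a problem on the half-plane $\{\rho>0,\ t\in\RR\}$:
$$C=\frac1{4\sqrt\pi}\,\sup_U\frac{\iint|U|^3\,d\rho\,dt}{\iint\rho\,|\nabla U|^2\,d\rho\,dt\,\big(\iint|U|^2\,d\rho\,dt\big)^{1/2}}.$$
\end{rem}

\begin{rem}
Many other groups have reflections. On the free step two algebra $\RR^k\oplus\Lambda^2\RR^k$, the reflection of $\RR^k$ in a hyperplane $e^\perp$ extends to a reflection with $\fa=\RR e\oplus(e\wedge\RR^k)$. The solutions of Theorem \ref{whole} and the extremals of Theorem \ref{ext} are thus $O(k)$-invariant after a translation.

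For an example of arbitrary step, take the strictly upper triangular matrices, with the matrices $E_{j,j+1}$ orthonormal. Conjugation by any matrix $\mathrm{diag}(1,\dots,1,-1,\dots,-1)$ containing both signs is a reflection.
\end{rem}

\end{document}
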